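\documentclass[reqno,12pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\CPl}{\CP^\infty_{-1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\tb}{\tilde\beta}
\newcommand{\moddd}{/\!\!/}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\Ker}{\operatorname{Ker}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Integral homology of the stable mapping class group}
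\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We compute the integral homology groups of the mapping class group $\Gamma_{g,n}$ in the stable range. They are obtained from the Bockstein spectral sequence of $\Omega^\infty\CPl$, which we determine at every prime; its first page is the mod $p$ homology found by Galatius. We also prove Galatius' conjecture that the Miller--Morita--Mumford classes are as divisible in integral cohomology as they are modulo torsion.
\end{abstract}

\maketitle

\section{Introduction}

Write $\Gamma_{g,n}$ for the mapping class group, relative to the boundary, of a compact connected oriented surface of genus $g$ with $n$ boundary circles, and put $\Gamma_\infty=\colim_g\Gamma_{g,1}$. Harer's stability theorem \cite{H}, with the range obtained in \cite{Bo,RW}, gives
\[
  H_d(\Gamma_{g,n};\Z)\cong H_d(\Gamma_\infty;\Z)\qquad\text{for } 3d\le 2g-2 .
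\]
Our aim is to compute these groups for all $d$.

\subsection{The theorems of Madsen--Weiss and Galatius}

Madsen and Weiss \cite{MW} proved that $B\Gamma_\infty$ is homology equivalent to the basepoint component $Z=\Omega^\infty_0\CPl$. In particular its rational cohomology is $\Q[\kappa_1,\kappa_2,\dots]$, where $\kappa_i$ is the Miller--Morita--Mumford class of degree $2i$. Galatius \cite{G1} computed the algebra $H_*(Z;\F_p)$ for every prime $p$. His result determines how many cyclic summands of $p$-power order occur in $H_d(\Gamma_\infty;\Z)$, but not what their orders are.

Ebert \cite{E} found the integral groups for $d\le4$. Galatius, Madsen and Tillmann \cite{GMT} studied the integral cohomology modulo torsion. They showed that the largest divisor $D_i$ of $\kappa_i$ in that quotient has $p$-adic valuation
\begin{equation}\label{eq:D}
  v_p(D_i)=\begin{cases}1+v_p(i+1)&\text{if $p-1$ divides $i+1$,}\\ 0&\text{otherwise.}\end{cases}
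\end{equation}
To our knowledge the orders of the torsion in general degrees have not been determined before.

\subsection{Outline and statement of results}

Fix a prime $p$, possibly $2$, and put $q=2(p-1)$. Consider sequences $I=(\epsilon_1,s_1,\dots,\epsilon_k,s_k)$ of integers with $\epsilon_l\in\{0,1\}$ and $s_l\ge\epsilon_l$. Such a sequence has \emph{length} $k$, and its \emph{degree} and \emph{excess} are
\[
  |I|=\sum_{l\ge1}(qs_l-\epsilon_l),\qquad e(I)=2s_1-\epsilon_1-\sum_{l\ge2}(qs_l-\epsilon_l),
\]
with $e(\emptyset)=\infty$. It is \emph{admissible} if $s_l\le ps_{l+1}-\epsilon_{l+1}$ for all $l<k$. Let $\cA$ be the set of nonempty admissible sequences with $e(I)>0$ and all $\epsilon_l=0$, and let $\cB\subset\cA$ consist of those of length at least $2$. The \emph{level} $j(I)$ of $I\in\cA$ is the largest $j$ such that $p^j$ divides every $s_l$. Define
\[
  \mathsf u=\sum_{i\ge0}\ \sum_{\substack{\epsilon_1=0\\ e(I)>2i}}t^{2i+|I|},\qquad
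  \mathsf v=\sum_{\substack{\epsilon_1=0,\ e(I)\ge0\\ \text{some }\epsilon_l=1}}t^{|I|},\qquad
  \mathsf b=\sum_{I\in\cB}t^{|I|},
\]
where $I$ is always nonempty and admissible, and define integers $\nu_n$ by
\[
  \sum_n\nu_nt^n=\mathsf u-t^{-1}\mathsf v-t^{-2}\mathsf b .
\]

Let $M(n,s)$ be the chain complex over $\Zp$ with basis $y,z$ in degrees $n,n-1$ and with $dy=p^sz$. Let $\Zp[n]$ be a copy of $\Zp$ in degree $n$. For a direct sum $C$ of such complexes, $S[C]$ denotes the free graded commutative differential algebra on $C$. It is polynomial on the even generators and exterior on the odd ones, also when $p=2$.

\begin{thm}\label{thm:main}
  The integers $\nu_n$ are nonnegative, and for
  \[
    C=\bigoplus_{i\ge1}\Zp[2i]\ \oplus\ \bigoplus_{I\in\cB}M\bigl(|I|-2,\,j(I)+2\bigr)\ \oplus\ \bigoplus_n M(n,1)^{\nu_n}
  \]
  there is an isomorphism of graded groups
  \[
    H_*(\Gamma_\infty;\Zp)\cong H_*(S[C]).
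  \]
  The mod $p$ Bockstein spectral sequences of $Z$ and $S[C]$ are isomorphic as spectral sequences of algebras, from $E^1$ on if $p$ is odd and from $E^2$ on if $p=2$.
\end{thm}

The theorem turns into the following formula for the torsion.

\begin{cor}\label{cor:count}
  For $r\ge1$ put
  \[
    \mathsf p_r=\prod_{i\ge1}\frac1{1-t^{2i}}\ \prod_{M(n,s)}\frac{1+t^{n_r-1}}{1-t^{n_r}},\qquad n_r=p^{\max(r-s,0)}n,
  \]
  where the second product runs over the summands of $C$ with $n$ even. For $r=1$ include the further factor $\prod_{n\ \odd}\bigl((1+t^n)/(1-t^{n-1})\bigr)^{\nu_n}$. Then the number of summands $\Z/p^r$ in $H_d(\Gamma_\infty;\Z)$ is the coefficient of $t^d$ in $(\mathsf p_r-\mathsf p_{r+1})/(1+t)$.
\end{cor}

The first groups are listed below. The rows with $d\le4$ agree with \cite{E}.
\[
\begin{array}{r|l}
 d & H_d(\Gamma_\infty;\Z)\\ \hline
 1 & 0\\
 2 & \Z\\
 3 & \Z/4\oplus\Z/3\\
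 4 & \Z^2\\
 5 & \Z/2\oplus\Z/4\oplus\Z/3\\
 6 & \Z^3\oplus\Z/2\\
 7 & \Z/2\oplus(\Z/4)^3\oplus\Z/8\oplus(\Z/3)^4\oplus\Z/5\\
 8 & \Z^5\oplus(\Z/2)^3\\
 9 & (\Z/2)^5\oplus(\Z/4)^4\oplus(\Z/8)^2\oplus(\Z/3)^5\oplus\Z/5\\
 10 & \Z^7\oplus(\Z/2)^6\oplus\Z/4\oplus(\Z/3)^2
\end{array}
\]

The classes that account for the summands indexed by $\cB$ have analogues for sequences of length one, and these give our second result.

\begin{thm}\label{thm:kappa}
  For every $i\ge1$, the class $\kappa_i$ is divisible by $D_i$ in $H^{2i}(\Gamma_\infty;\Z)$, and $D_i$ is its largest divisor.
\end{thm}

This is Conjecture~1.6 of \cite{G2}; see also \cite[Remark 1.3]{GMT}. Those papers obtain the factors $p$ and $p^2$ of $D_i$. At odd primes, Madsen's integral Riemann--Roch theorem \cite[Theorem A]{Ma} gives the divisibility up to an error of order $p$.

The proofs take the mod $p$ results of \cite{G1} as input. In Section~\ref{sec:prim} we study the Bockstein on the indecomposables of $H_*(Z;\F_p)$. Section~\ref{sec:int} contains the main step. There we map $\CPl$ to $\Sigma^{-2}BP$ and use Witt vectors in the cohomology of $\Omega^\infty BP$ to produce integral cohomology classes of $Z$. These classes satisfy relations which determine the higher Bocksteins modulo decomposables. In Section~\ref{sec:homology} we show that there are no other differentials, apart from those forced on products and $p$th powers.

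\section{Recollections}\label{sec:rec}

Homology and cohomology have coefficients in $\F_p$ unless others are shown. We write $\sigma$ for the suspension in both, $\beta$ for the mod $p$ Bockstein, and $\tb$ for the Bockstein with values in $\Zp$-cohomology. Signs that depend only on degrees are ignored.

\subsection{Hopf algebras}

Our Hopf algebras over $\F_p$ are connected, commutative, cocommutative and of finite type. As usual $P$ and $Q$ denote primitives and indecomposables, $\xi x=x^p$, and $\moddd$ denotes a cokernel. We use the following facts from \cite{MM}.
\begin{enumerate}[(H1)]
\item The map $PH\to QH$ is bijective in odd degrees.
\item A Hopf subalgebra of a polynomial Hopf algebra is polynomial.
\item A surjection of primitively generated Hopf algebras is onto on primitives. Dually, if $\xi$ vanishes on $H$ in positive degrees, then $QH'\to QH$ is injective for every Hopf subalgebra $H'$.
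\end{enumerate}
We also need a truncated form of a standard fact.

\begin{lem}\label{lem:trunc}
  Let $S$ be a connected free graded commutative $\F_p$-algebra with a counital multiplicative coproduct defined in degrees $\le d$. Let $x\neq0$ be primitive, with $0<|x|\le d$. If $|x|$ is odd, then $x$ is indecomposable. If $|x|$ is even, then $x$ is not in the ideal generated by the odd generators.
\end{lem}
\begin{proof}
  Let $\rho$ be the coproduct followed by the projection $S\otimes S\to S\otimes QS$. It is a derivation. For a generator $x_i$, the element $\rho(x_i)$ equals $1\otimes x_i$ plus terms $c\otimes x_l$ with $|x_l|<|x_i|$, so the $\rho(x_i)$ are linearly independent over $S$. If $x$ is primitive and decomposable, then $\rho(x)=0$. All partial derivatives of $x$ then vanish, so $x$ is a polynomial in the $p$th powers of the even generators. Both claims follow.
\end{proof}

\subsection{Homology operations}

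Our reference is \cite[Part I]{CLM}. For $p=2$ we write $Q^s$ for the operation usually called $Q^{2s}$, so that $\beta Q^s$ is the usual $Q^{2s-1}$. At every prime, $Q^I=\beta^{\epsilon_1}Q^{s_1}\cdots\beta^{\epsilon_k}Q^{s_k}$ then has degree $|I|$. We have $Q^sx=0$ if $2s<|x|$, and $Q^sx=x^p$ if $2s=|x|$. For $|x|=2s-1$ put $Q_1x=Q^sx$. Thus $\sigma Q_1x=(\sigma x)^p$, and $\beta Q_1x=x^2$ when $p=2$.

Call an algebra \emph{free} if it is free graded commutative and $p$ is odd, or if it is polynomial and $p=2$. For connected $Y$, the algebra $H_*(QY)$ is free on the classes $Q^Ia$. Here $a$ runs through a basis of $\tilde H_*(Y)$, and $I$ is admissible with $e(I)+\epsilon_1>|a|$ for odd $p$, or $e(I)>|a|$ for $p=2$. The same holds for $Q_0S^0$ and $Q_0\CP^\infty_+$ once the classes of positive degree are translated to the basepoint component. We write $\iota$ for the generator of $\tilde H_0(S^0)$ and $\iota_n=\sigma^n\iota$.

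Let $Y$ be $S^1$ or $\Sigma\CP^\infty_+$. Then $H_*(QY)$ is primitively generated, and its primitives have as basis the $Q^Ia$ with $I$ admissible and $e(I)\ge|a|$. Call $Q^Ia$ a \emph{top} if $I\ne\emptyset$, $\epsilon_1=0$ and $e(I)>|a|$, and call the Bockstein of a top a \emph{bottom}. The basis consists of the classes $a$, the tops, the bottoms, and the $p$th powers of the even basis elements.

\subsection{The Bockstein spectral sequence}

Let $W$ be a connected infinite loop space of finite type, and suppose that $H=H_*(W)$ is free. For odd $p$ put $\bar H=H$. For $p=2$ let $\bar H$ be the quotient of $H$ by the ideal generated by the $x^2$ and $Q_1x$ with $|x|$ odd.

\begin{lem}\label{lem:bar}
  Let $p=2$ and suppose that $Q_1$ is injective on $(QH)_\odd$. Then $\bar H$ is a differential Hopf algebra, it is free graded commutative on $QH/Q_1(QH)_\odd$, and $H\to\bar H$ is an isomorphism on $\beta$-homology.
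\end{lem}
\begin{proof}
  By (H1) we may choose polynomial generators whose odd members form towers $x_0,\ x_1=Q_1x_0,\ x_2=Q_1x_1,\dots$ of primitive elements. By the Cartan formula, the ideal is generated by the primitive elements $x_i^2$ and $x_{i+1}$ for $i\ge0$. Since $\beta x_{i+1}=x_i^2$, the subalgebra $H'$ they generate is, as a complex, a tensor product of Koszul complexes, and so has homology $\F_2$. Finally $H$ is a free $H'$-module and $\bar H=H\otimes_{H'}\F_2$.
\end{proof}

We assume this injectivity whenever $p=2$. Let $(\bar E^r,\beta_r)$ be the homology Bockstein spectral sequence of $W$, with its first page replaced by $\bar H$. It is a spectral sequence of Hopf algebras, and for $y\in\bar E^r$ of even degree
\begin{equation}\label{eq:power}
  \beta_{r+1}(y^p)=y^{p-1}\beta_ry .
\end{equation}
This is \cite[Proposition 6.8]{May}. The extra term $Q_1\beta y$ that occurs there for $p=2$ and $r=1$ is zero in $\bar H$.

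Let $C$ be a direct sum of complexes $\Zp[n]$ and $M(n,s)$, with $s=1$ whenever $n$ is odd. The Bockstein spectral sequence of $S[C]$ is the tensor product of those of the summands. The summand $M(n,1)$ with $n$ odd has $E^2=\F_p$. The summand $M(n,s)$ with $n$ even has $E^1=\dots=E^s$ and
\begin{equation}\label{eq:elem}
  E^{s+i}=\F_p[y^{p^i}]\otimes E[y^{p^i-1}z],\qquad \beta_{s+i}(y^{p^i})=y^{p^i-1}z\qquad(i\ge0).
\end{equation}
A \emph{realisation} of $C$ in $W$ assigns an element of $\bar H$ to each basis element of $C$, as follows. The generator of $\Zp[n]$ goes to a permanent cycle. For $M(n,s)$, the image of $y$ survives to $\bar E^s$, and the image of $z$ represents its differential $\beta_s$.

\begin{lem}\label{lem:compare}
  A realisation induces a map of spectral sequences of algebras $E^r(S[C])\to\bar E^r$. It is an isomorphism if the assigned elements form a basis of $Q\bar H$.
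\end{lem}
\begin{proof}
  The differentials are derivations, so it suffices to check on each page that the map commutes with them on the generators in \eqref{eq:elem}. This follows from \eqref{eq:power}. An isomorphism on the first page gives an isomorphism on every page.
\end{proof}

\subsection{Homology with coefficients in $\F_p$}

The circle transfer $\partial$ gives a fibration of infinite loop spaces
\[
  F\xrightarrow{\ \omega\ }X\xrightarrow{\ \partial\ }B,\qquad F=\Omega^\infty\Sigma\CPl,\quad X=Q\Sigma\CP^\infty_+,\quad B=Q_0S^0 .
\]
We have $Z=\Omega_0F$, $\pi_1F=\Z$ and $\pi_1Z=0$. Put $A=H_*(Z)$ and $\Lambda=H_*(B)\moddd\partial_*$. Let $a_{2i+1}$ generate $H_{2i+1}(\Sigma\CP^\infty_+)$, and let $\kappa\in H^{2i+1}(X;\Z)$ be the dual stable class. Then $\sigma\omega^*\kappa=\kappa_i$ by \cite[Theorem 3.1]{GMT}.

\begin{thm}[Galatius \cite{G1}]\label{thm:G}\leavevmode
  \begin{enumerate}[(i)]
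  \item The algebra $\Lambda$ is polynomial on the classes $Q^I\iota$ with $I\in\cA$. The image of $\partial_*$ in $QH_*(B)$ is spanned by the generators $Q^I\iota$ with some $\epsilon_l=1$. If $q\mid m$, then $\partial_*a_{m-1}=\pm\beta Q^{m/q}\iota$ modulo decomposables and monomials of length $2$.
  \item There is an exact sequence
    \[
      0\to T\to PH_*(F)\xrightarrow{\ \omega_*\ }PH_*(X)\xrightarrow{\ \partial_*\ }PH_*(B),
    \]
    and the line $E^2_{-1,*}$ of the Eilenberg--Moore spectral sequence gives isomorphisms $T_{m-1}\cong P\Lambda_m$.
  \item For odd $p$, the map $\sigma\colon QA\to PH_{\ge2}(F)$ is onto. If $\mathcal Y\subset A$ suspends to a basis, then $A$ is free on $\mathcal Y$ and the $\beta Q_1y$ for $y\in\mathcal Y$ of odd degree.
  \item For $p=2$, the map $A\to H_*(\Omega_0X)$ is injective.
  \end{enumerate}
\end{thm}

These are Theorems 1.1--1.4, Corollary 1.5, Theorems 4.1, 4.2 and 7.5, and \S7.3 of \cite{G1}. The formula for $\partial_*a_{m-1}$ is due to Mann, Miller and Miller \cite{MMM}. Note that $T$ is concentrated in odd degrees.

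\section{Homological algebra of primitive elements}\label{sec:prim}

For a connected infinite loop space $W$ put
\[
  L(W)=PH_*(W)/\xi PH_\ev(W).
\]
This is a chain complex with differential $\beta$. For $Y=S^1$ or $\Sigma\CP^\infty_+$, the complex $L(QY)$ has a basis of classes $a$, tops and bottoms, so
\begin{equation}\label{eq:HL}
  H_*(L(QY))=\tilde H_*(Y).
\end{equation}
Since $H_1(F;\Z)=\Z$, the part of $L(F)$ in degree $1$ splits off as a complex.

\begin{lem}\label{lem:QA}
  The algebra $A$ is free, and $Q_1$ is injective on $(QA)_\odd$. The map $\sigma\colon QA\to PH_{\ge2}(F)$ is onto. Its kernel is zero for $p=2$, and is $\beta Q_1(QA)_\odd\cong(QA)_\odd$ for odd $p$. It induces a quasi-isomorphism of degree one
  \[
    Q\bar A\to L(F)_{\ge2}.
  \]
\end{lem}
\begin{proof}
  For odd $p$, freeness and the description of $\sigma$ are Theorem~\ref{thm:G}(iii). For $p=2$, the algebra $A$ is polynomial by Theorem~\ref{thm:G}(iv) and (H2). The bar spectral sequence for $H_*(BZ)$ then starts from the exterior algebra on $\sigma QA$, which is generated in filtration one. It therefore collapses, and $\sigma\colon QA\to PH_*(BZ)$ is bijective. As $F\simeq S^1\times BZ$, we have $PH_*(BZ)=PH_{\ge2}(F)$.

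  At every prime $\sigma$ identifies $Q_1$ on $(QA)_\odd$ with $\xi$ on $PH_\ev(F)$. The latter is injective because $PH_\ev(F)$ embeds in the free algebra $H_*(X)$. So the last map is an isomorphism for $p=2$. For odd $p$ it is onto, and its kernel is the acyclic complex $Q_1(QA)_\odd\oplus\beta Q_1(QA)_\odd$.
\end{proof}

Let $J=\partial_*PH_*(X)$ and $L(J)=J/\xi J_\ev$. Since $\xi$ is injective on $J_\ev$, Theorem~\ref{thm:G}(ii) gives short exact sequences of complexes
\begin{equation}\label{eq:ses}
  0\to T\to L(F)\to K\to0,\qquad 0\to K\to L(X)\to L(J)\to0,
\end{equation}
the second of which defines $K$.

The image of $\partial_*\colon H_*(X)\to H_*(B)$ is primitively generated, and its primitives are $J$ by (H3). The cokernel $\Lambda$ is polynomial, so $H_*(B)$ is the tensor product, as an algebra, of this image and $\Lambda$. By Theorem~\ref{thm:G}(i), the image is therefore free on primitive elements $b_I\equiv Q^I\iota$, one for each generator with some $\epsilon_l=1$. Hence $J$ has as basis the $b_I$ and their nonzero iterated $p$th powers.

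\begin{lem}\label{lem:J}
  The homology of $L(J)$ is concentrated in odd degrees, and $H_{m-1}(L(J))\cong Q\Lambda_m$. A cycle $c$ corresponds to $y$ when
  \[
    \sigma c\in\beta(\sigma y+\sigma L(J))\quad\text{in } L(QS^1).
  \]
\end{lem}
\begin{proof}
  A basis of $L(J)$ consists of the $b_I$, together with the squares of the odd $b_I$ if $p=2$. We have $\sigma b_I=Q^I\iota_1$. Comparing bases, we see that the kernel of $\sigma\colon L(J)\to L(QS^1)$ has as basis the $Q_1b_I$ and $\beta Q_1b_I$ with $|I|$ odd. So the kernel is acyclic. The cokernel has as basis $\iota_1$ and the $Q^I\iota_1$ with $I\in\cA$, all of odd degree. By \eqref{eq:HL} the homology of $L(QS^1)$ is spanned by $\iota_1$, and the claim follows from the long exact sequence.
\end{proof}

Write $\cA_m$ and $\cB_m$ for the sets of sequences of degree $m$ in $\cA$ and $\cB$. They are empty unless $q\mid m$. If $q\mid m$, then $\cA_m=\{I_0\}\cup\cB_m$ with $I_0=(0,m/q)$, and
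\[
  j(I)\le j(I_0)=v_p(m/q)\qquad\text{for all } I\in\cA_m .
\]
The Bockstein on $L(QS^1)$ preserves the length of monomials. So by Theorem~\ref{thm:G}(i), the cycle $\partial_*a_{m-1}$ corresponds to an element
\begin{equation}\label{eq:ym}
  y_m=\pm Q^{I_0}\iota+\text{longer monomials}\ \in Q\Lambda_m .
\end{equation}
The second sequence in \eqref{eq:ses}, with \eqref{eq:HL} and Lemma~\ref{lem:J}, now gives the homology of $K$.

\begin{prop}\label{prop:K}
  Let $m\ge4$ be even. If $q\nmid m$, then $H_{m-2}(K)=0$ and $H_{m-1}(K)\cong H_{m-1}(L(X))=\F_p$. If $q\mid m$, then $H_{m-1}(K)=0$, and $H_{m-2}(K)$ has as basis the classes $\beta c_I$ for $I\in\cB_m$. Here $c_I\in L(X)$ is any element whose image in $L(J)$ is a cycle corresponding to $Q^I\iota$.\qed
\end{prop}

\section{Integral cohomology classes}\label{sec:int}

\subsection{Primitive classes on free infinite loop spaces}

An integral class on an $H$-space is \emph{primitive} if its pullback along the multiplication is the sum of its pullbacks along the two projections. Suspension classes are primitive. The first part of the next lemma is a familiar transfer argument; compare \cite[Theorem 5.5]{Ma}.

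\begin{lem}\label{lem:orderp}
  Let $Y$ be $S^1$ or $\Sigma\CP^\infty_+$, and let $\gamma\in H^d(QY;\Zp)$ be primitive, with $d$ odd. Let $\gamma_0$ be the stable class with the same restriction to $Y$. Then $\gamma=\gamma_0+\tb k$ for some $k\in H^{d-1}(QY)$ that vanishes on all tops and on $\xi PH_\ev(QY)$.
\end{lem}
\begin{proof}
  We may assume $\gamma_0=0$. The Snaith splitting of $\Sigma^\infty(QY)_+$ into extended powers $D_nY$ is multiplicative \cite[VII.5]{LMS}. The component $\gamma_n$ of $\gamma$ on $D_nY$ therefore vanishes on $D_iY\wedge D_{n-i}Y$ for $0<i<n$. By the transfer, $\binom ni\gamma_n=0$. For $n\ge2$ these binomial coefficients are not all divisible by $p^2$, and $\gamma_1=0$. Hence $p\gamma=0$, and $\gamma=\tb k$ for some $k$.

  Let $R\subset H_{d-1}(QY)$ consist of the reductions of integral torsion classes. We may change $k$ by the reduction of any integral class, that is, by any functional vanishing on $R$. Let $G$ be spanned by the even tops and their iterated $p$th powers. Let $G'$ be spanned by the $(\beta x)^{p^i}$ with $i\ge1$ and $\beta x$ an even bottom. We want $k$ to vanish on $G\oplus G'$ in degree $d-1$.

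  We have $(\beta x)^{p^i}=\beta(x(\beta x)^{p^i-1})$. So $G'\subset R$, and $k$ vanishes on $G'$ because $\beta k$ is primitive. Next apply Lemma~\ref{lem:compare} to $QY$, using the classes $a$ and those tops and bottoms that remain nonzero in $\bar H$. It shows that $R$ maps into the ideal of $\bar H$ generated by the bottoms, while $G$ embeds in the quotient by this ideal. Thus $G\cap R=0$, and we can change $k$ so that it also vanishes on $G$.
\end{proof}

\subsection{Witt vectors}

Let $BP_n=\Omega^\infty\Sigma^nBP$; for $n=0$ we mean the basepoint component when speaking of homology. We use two structure theorems.

By Wilson \cite{W1}, the $\Zp$-homology of $BP_n$ is torsion free. For even $n\ge0$ both it and its dual are polynomial on even generators. The homology of $BP_1$ is exterior on the suspensions of generators of the homology of $\Omega BP_1$. In particular every primitive class in $H^m(BP_0;\Zp)$ is the suspension of a primitive class on $BP_1$.

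By Ravenel and Wilson \cite{RaW}, the Hopf algebra $H^*(BP_0;\Zp)$, being bipolynomial, is a tensor product of Witt Hopf algebras $\Zp[x_{\alpha,0},x_{\alpha,1},\dots]$. In these the elements
\[
  w_{\alpha,j}=x_{\alpha,0}^{p^j}+px_{\alpha,1}^{p^{j-1}}+\dots+p^jx_{\alpha,j}
\]
are primitive, and their reductions $x_{\alpha,0}^{p^j}$ form a basis of the mod $p$ primitives.

Let $\eta$ be the unit of $BP$. Since $BP^0(\Sigma\CP^\infty_+)=0$, the stable map $\eta\partial$ is null. Fix a nullhomotopy. It induces an infinite loop map $\theta\colon F\to BP_{-1}$, and $\eta$ induces a map of Hopf algebras $\eta_*\colon\Lambda\to H_*(BP_0)$. The following fact is known from work of Wilson \cite{W2} and Kashiwabara \cite{K}. We include a proof.

\begin{lem}\label{lem:inj}
  The map $\eta_*\colon Q\Lambda\to QH_*(BP_0)$ is injective.
\end{lem}
\begin{proof}
  We claim that for even $n\ge2$ the classes $Q^I\iota_n\in H_*(BP_n)$ are linearly independent, where $I$ is admissible, possibly empty, with all $\epsilon_l=0$ and $e(I)\ge n$. The case $n=2$ gives the lemma, since $\sigma^2$ kills decomposables.

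  Among all nontrivial homogeneous relations, for all $n$, take one whose longest sequence is as short as possible. It does not involve the empty sequence, as $\iota_n\ne0$. Let $n'$ be the largest excess occurring in it, and suspend it to $BP_{n'}$. The terms of smaller excess vanish. The others become $(Q^{I'}\iota_{n'})^p$, where $I'$ is $I$ without its first operation. The sequences $I'$ are distinct, and admissibility gives $e(I')\ge n'$. Since $H_*(BP_{n'})$ is polynomial we may take the $p$th root. This is a shorter relation, a contradiction.
\end{proof}

Let $\delta_I$, for $I\in\cA$, be the basis of $P(\Lambda^*)=(Q\Lambda)^*$ dual to the $Q^I\iota$. The Nishida relations give $\delta_I^p=\delta_{pI}$, as in \cite[\S5.1, \S7.3]{G1}. So $\xi^jP(\Lambda^*)$ is spanned by the $\delta_I$ with $j(I)\ge j$.

\begin{lem}\label{lem:witt}
  There are classes $w_I,x_I\in H^m(BP_0;\Zp)$, for $I\in\cA_m$, with the following properties. The class $w_I$ is primitive, $\eta^*w_I=\delta_I$ in $\Lambda^*$, and $w_I\equiv p^{j(I)}x_I$ modulo decomposables. The $\eta^*x_I$ restrict to a basis of $(P\Lambda_m)^*$.
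\end{lem}
\begin{proof}
  By Lemma~\ref{lem:inj}, $\eta^*$ maps the mod $p$ primitives onto $P(\Lambda^*)$. Choose a set of indices $\alpha$ for which the $\eta^*x_{\alpha,0}$ form a basis of $P(\Lambda^*)/\xi P(\Lambda^*)$, and use only these indices. As $\xi$ is injective on $P(\Lambda^*)$, the $\eta^*w_{\alpha,j}$ form a basis of $P(\Lambda^*)$.

  The map from the tensor product of the chosen Witt algebras, reduced mod $p$, to $\Lambda^*$ is thus bijective on primitives, and hence injective. Both sides have the Poincar\'e series of a polynomial algebra on $Q\Lambda$, so the map is an isomorphism. Therefore the $\eta^*x_{\alpha,j}$ form a basis of $Q(\Lambda^*)=(P\Lambda)^*$.

  The bases $\{\delta_I\}$ and $\{\eta^*w_{\alpha,j}\}$ are both adapted to the filtration by the $\xi^jP(\Lambda^*)$. So $\delta_I=\sum_{j\ge j(I)}c_{I,\alpha,j}\,\eta^*w_{\alpha,j}$ for integers $c_{I,\alpha,j}$ whose diagonal blocks $j=j(I)$ are invertible mod $p$. Put
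  \[
    w_I=\sum c_{I,\alpha,j}\,w_{\alpha,j},\qquad x_I=\sum c_{I,\alpha,j}\,p^{\,j-j(I)}x_{\alpha,j}.\qedhere
  \]
\end{proof}

\subsection{The main relation}

The next proposition is a secondary construction in the spirit of \cite{G2}, where Steenrod operations are used to divide $\kappa_i$ by $p$ and $p^2$.

\begin{prop}\label{prop:rel}
  Let $m\ge4$ be divisible by $q$. For $I\in\cA_m$ there are $\zeta_I\in H^{m-1}(F;\Zp)$, $\mu_I\in\Zp$ and $k_I\in H^{m-2}(X)$ such that
  \begin{equation}\label{eq:rel}
    p^{\,j(I)+1}\zeta_I=\omega^*(\mu_I\kappa+\tb k_I)
  \end{equation}
  and the following hold.
  \begin{enumerate}[(i)]
  \item The $\zeta_I$ restrict to a basis of $(T_{m-1})^*$.
  \item Each $k_I$ defines a functional on $L(X)$. If $c\in L(X)$ maps to a cycle in $L(J)$ corresponding to $y\in Q\Lambda_m$, then $\langle\mu_I\kappa+\beta k_I,c\rangle=\langle\delta_I,y\rangle$.
  \item The number $\mu_{I_0}$ is a unit, and $k_{I_0}$ vanishes on $PH_*(X)$.
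  \end{enumerate}
\end{prop}
\begin{proof}
  Put $\zeta_I=\theta^*\sigma x_I$. The nullhomotopy maps the fibration $F\to X\to B$ to the path fibration over $BP_0$. For a path fibration, the edge homomorphism to $E^2_{-1,*}$ is the suspension \cite[Proposition 2.13]{G1}. By naturality of the Eilenberg--Moore spectral sequence, $\sigma\theta_*\colon T_{m-1}\to H_m(BP_0)$ is therefore identified with $\eta_*$ on $P\Lambda_m$. So (i) follows from Lemma~\ref{lem:witt}.

  Now deloop once. We get a fibration $F'\to X'\to QS^1$ with $X'=Q\Sigma^2\CP^\infty_+$, and a map $\theta'\colon F'\to BP_0$. Write $w_I=\sigma w'$ with $w'\in H^{m+1}(BP_1;\Zp)$ primitive. By Lemma~\ref{lem:orderp}, $\eta^*w'=\tb g$ for some $g\in H^m(QS^1)$ that vanishes on tops and on $\xi PH_\ev(QS^1)$.

  Replace $X'\to QS^1$ by an inclusion. The nullhomotopy lifts $\eta^*w'$ to a class in $H^{m+1}(QS^1,X';\Zp)$; let $h$ be a relative cocycle representing it. Since $[h]=\tb g$ on $QS^1$, there is an integral cochain $\tilde g$ on $QS^1$ that represents $g$ mod $p$ and satisfies $d\tilde g=ph$. Its restriction to $X'$ is a cocycle. The class $\gamma'\in H^m(X';\Zp)$ of this cocycle reduces to $\partial^*g$, and its coboundary in the exact sequence of the pair is $p[h]$.

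  Pull this equation back along the canonical map from the pair $(\operatorname{cone}F',F')$ to $(QS^1,X')$. The result is $p\,\theta'^*w_I=\omega^*\gamma'$ in $H^m(F';\Zp)$. Suspension kills decomposables, so $\sigma w_I=p^{j(I)}\sigma x_I$, and therefore
  \[
    p^{\,j(I)+1}\zeta_I=\omega^*\gamma,\qquad \gamma=\sigma\gamma'\in H^{m-1}(X;\Zp).
  \]
  Lemma~\ref{lem:orderp} writes $\gamma=\mu_I\kappa+\tb k_I$, where $k_I$ vanishes on tops and on $\xi PH_\ev(X)$. This proves \eqref{eq:rel}.

  For $c\in L(X)$ we have
  \begin{equation}\label{eq:pair}
    \langle\gamma,c\rangle=\langle g,\sigma\partial_*c\rangle ,
  \end{equation}
  and $g$ is a functional on $L(QS^1)$. In the situation of (ii), $\sigma\partial_*c=\beta(\sigma y+\sigma c')$ with $c'\in L(J)$. Since $\eta_*$ kills $J$, the right side of \eqref{eq:pair} is $\langle\eta^*w',\sigma y\rangle=\langle\delta_I,y\rangle$. This proves (ii).

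  Finally let $I=I_0$. Taking $c=a_{m-1}$ in (ii) and using \eqref{eq:ym} shows that $\mu_{I_0}$ is a unit. The class $g$ vanishes on tops, and its value on a bottom $\beta Q^{I'}\iota_1$ is $\langle\delta_{I_0},Q^{I'}\iota\rangle$. So $g$ vanishes on all monomials of length at least $2$. If $c=Q^{I'}a$ with $I'\ne\emptyset$, then $\sigma\partial_*c=Q^{I'}\sigma\partial_*a$ is a sum of such monomials, because the Adem relations preserve length. By \eqref{eq:pair}, $\gamma$ vanishes on every top. So does $\kappa$, and hence $k_{I_0}$ vanishes on every bottom. It also vanishes on tops and $p$th powers, and there is no class $a$ of even degree. This proves (iii).
\end{proof}

By (iii) we have $\sigma\omega^*k_{I_0}=0$ in $H^*(Z)$. Suspending \eqref{eq:rel} gives, for $m=2i+2$,
\begin{equation}\label{eq:div}
  p^{\,1+v_p(i+1)}\,\sigma\zeta_{I_0}=\mu_{I_0}\kappa_i\qquad\text{in } H^{2i}(Z;\Zp).
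\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
  By \eqref{eq:D} and \eqref{eq:div}, the class $\kappa_i$ is divisible by $D_i$ after localisation at each prime. Hence it is divisible by $D_i$. It has no larger divisor, since it has none modulo torsion.
\end{proof}

\subsection{A chain map}

For even $n\ge2$ put $m=n+2$ and
\[
  N(n)=\Zp[n]\oplus\bigoplus_{I\in\cB_m}M(n,j(I)+2),\qquad N=\bigoplus_nN(n).
\]
We define a chain map $\phi\colon\tilde C_*(Z;\Zp)\to N$. Its component in $\Zp[n]$ is a cocycle representing $\kappa_{n/2}$ if $q\nmid m$, and representing $\sigma\zeta_{I_0}$ if $q\mid m$. For $I\in\cB_m$ put
\[
  \zeta'_I=\zeta_I-p^{\,j(I_0)-j(I)}\mu_I\mu_{I_0}^{-1}\zeta_{I_0}.
\]
By \eqref{eq:rel} and \eqref{eq:div}, $p^{j(I)+1}\sigma\zeta'_I=\tb\sigma\omega^*k_I$. Thus $\sigma\omega^*k_I$ lifts to an integral cochain whose coboundary is $p^{j(I)+2}$ times a cocycle representing $\sigma\zeta_I'$. This cochain and this cocycle form the component of $\phi$ in $M(n,j(I)+2)$.

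On mod $p$ homology, the components of $\phi$ are suspensions of classes that define functionals on $L(F)$. So $\phi$ induces a map $Q\bar A\to N/p$, and a map from $\bar E^r(Z)$ to the Bockstein spectral sequence of $N$.

\begin{prop}\label{prop:phi}
  The map $\phi\colon Q\bar A\to N/p$ is a quasi-isomorphism.
\end{prop}
\begin{proof}
  By Lemma~\ref{lem:QA} we may replace $Q\bar A$ by $L(F)_{\ge2}$. The $\zeta_I$ are integral classes, so they vanish on boundaries, and they detect $T$ in degrees $\ge3$. In degree $1$ there are no boundaries. The first sequence in \eqref{eq:ses} therefore gives a short exact sequence
  \[
    0\to T\to H_*(L(F))\to H_*(K)\to0 .
  \]
  We apply Proposition~\ref{prop:K}. If $q\nmid m$, the only homology in degrees $m-1$ and $m-2$ is one-dimensional and is detected by $\omega^*\kappa$.

  Suppose $q\mid m$. The homology in degree $m-1$ is $T_{m-1}$, and $\zeta_{I_0}$ and the $\zeta'_I$ form a basis of its dual by Proposition~\ref{prop:rel}(i). The homology in degree $m-2$ has as basis the $\beta c_{I'}$ for $I'\in\cB_m$. Parts (ii) and (iii) of Proposition~\ref{prop:rel} for $I_0$ give $\langle\kappa,c_{I'}\rangle=0$. Part (ii) for $I\in\cB_m$ then gives $\langle k_I,\beta c_{I'}\rangle=\langle\delta_I,Q^{I'}\iota\rangle$. So the $k_I$ form the dual basis.
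\end{proof}

\section{Homology of $\Omega^\infty\CPl$}\label{sec:homology}

It remains to realise $N$ in $Z$. Degrees divisible by $2p$ need a separate argument, because of the generators $y^{p^i-1}z$ in \eqref{eq:elem}.

\subsection{Degrees divisible by $2p$}

If $2p\mid n$ and $q\mid n+2$, then $p$ does not divide $(n+2)/q$, so every sequence in $\cA_{n+2}$ has level $0$. Thus for $2p\mid n$ the complex $N(n)$ is a sum of $\Zp[n]$ and copies of $M(n,2)$.

\begin{lem}\label{lem:2p}
  Let $2p\mid n$. The generator of $\Zp[n]$ is the image under $\phi$ of a class in $H_n(Z;\Zp)$. Every element of degree $n$ in $N(n)/p$ is the image of a $\beta$-cycle in $A$.
\end{lem}
\begin{proof}
  By the definition of $D_{n/2}$ there is an integral homology class on which $\kappa_{n/2}$ takes the value $D_{n/2}$. By \eqref{eq:D} and \eqref{eq:div}, its image generates $\Zp[n]$. This proves the first statement, and also the second unless $q\mid n+2$, which we now assume.

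  Let $H=H_*(\Omega_0X)$ and $T'=\Ker(QA\to QH)$. The suspension is injective on $(QA)_\odd$ and maps $T'$ into $T$, so $T'$ is concentrated in even degrees. The kernels of $\sigma$ on $QA$ and on $QH$ are zero for $p=2$, and lie in degrees $\equiv-2\pmod{2p}$ for odd $p$. Hence $\sigma\colon T'_n\to T_{n+1}$ is bijective. By Proposition~\ref{prop:rel}(i), $\phi$ maps $T'_n$ onto the degree $n$ part of $N(n)/p$.

  Let $A'$ be the Hopf algebra kernel of $A\to H\moddd\xi$. It is closed under $\beta$. The quotient $A\moddd A'$ embeds in $H\moddd\xi$, so by (H3) its indecomposables embed in $QH$. Therefore the image of $QA'$ in $QA$ is exactly $T'$. A nonzero element of $A'$ of least odd degree would be primitive, and by (H1) it would give a nonzero odd element of $T'$. So $A'$ is concentrated in even degrees, and $\beta A'=0$. Thus every element of $T'$ is represented by a cycle.
\end{proof}

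\subsection{The spectral sequence}

By Proposition~\ref{prop:phi}, the map $\phi\colon Q\bar A\to N/p$ is onto and has acyclic kernel. Write the kernel as $U\oplus\beta U$, and lift a basis of $U$ to $\bar A$. These lifts and their Bocksteins realise a direct sum $C'$ of complexes $M(d,1)$.

\begin{thm}\label{thm:realise}
  Each $N(n)$ has a realisation in $Z$ by elements whose images under $\phi$ form a basis of $N(n)/p$. Consequently
  \[
    \bar E^r(Z)\cong E^r(S[C'\oplus N])
  \]
  as spectral sequences of algebras.
\end{thm}
\begin{proof}
  The second statement follows from the first and Lemma~\ref{lem:compare}. For the first, let $N^r$ be the Bockstein spectral sequence of $N(n)$, and let $\phi^r\colon\bar E^r\to N^r$ be the induced map. It suffices to show that $\phi^r$ is onto in degree $n$ for every $r$. Indeed, the generator of $\Zp[n]$ then lifts to a permanent cycle, since $Z$ has finite type. The generator $y$ of a summand $M(n,s)$ lifts to an element that survives to $\bar E^s$. A representative of its differential maps to $z$, modulo the corresponding generators of the summands with smaller $s$.

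  We use induction on $n$. If $2p\mid n$, the surjectivity is Lemma~\ref{lem:2p}. Assume $2p\nmid n$. Let $\cS^r$ be the Bockstein spectral sequence of $S[C'\oplus\bigoplus_{n'<n}N(n')]$, and let $f^r\colon\cS^r\to\bar E^r$ be given by the realisations already chosen. The map $f^1$ is injective. Since $A_1=0$, the sequence
  \begin{equation}\label{eq:exact}
    \cS^r\xrightarrow{\ f^r\ }\bar E^r\xrightarrow{\ \phi^r\ }N^r\to0
  \end{equation}
  is exact in degrees $\le n$ when $r=1$. In particular $f^1$ is bijective in degrees $\le n-2$. By induction on $r$, every $f^r$ is then bijective in degrees $\le n-3$ and onto in degree $n-2$.

  The reduced coproduct of an element of $\bar E^r$ of degree $\le n-1$ involves only degrees between $2$ and $n-3$. We may therefore transport it along $f^r$. This gives a multiplicative coproduct on $\cS^r$ in degrees $\le n-1$, for which every element of $\Ker f^r$ is primitive. By \eqref{eq:elem}, $\cS^r$ is free graded commutative, so Lemma~\ref{lem:trunc} applies.

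  \smallskip\noindent\emph{Claim 1. Each $f^r$ is injective in degree $n-2$.}
  Suppose $x\ne0$ lies in the kernel, so that $r\ge2$. Then $x$ is a cycle, because $f^r$ is injective in degree $n-3$. By Lemma~\ref{lem:trunc} it is not in the ideal generated by the odd generators. For $r\ge2$ that ideal contains all boundaries in $\cS^r$. So $x$ gives a nonzero element of $\Ker f^{r+1}$ and, continuing in this way, of $\Ker f^\infty$. But $f^\infty$ is onto in degree $n-2$. In that degree its source and target have the same dimension, namely that of $\Q[\kappa_1,\kappa_2,\dots]$. This is a contradiction.

  \smallskip\noindent\emph{Claim 2. Each $f^r$ is injective in degree $n-1$.}
  By Lemma~\ref{lem:trunc}, a nonzero element of the kernel is indecomposable. Let $r\ge2$. The odd generators of $\cS^r$ are of two kinds. The classes $z$ from the $N(n')$ have degree at most $n-3$. The classes $y^{p^i-1}z$ with $i\ge1$ have degree $\equiv-1\pmod{2p}$. Since $2p\nmid n$, there is no generator of degree $n-1$.

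  \smallskip
  We now show by induction on $r$ that \eqref{eq:exact} is exact in degrees $\le n$. Let $x\in N^r$ be a cycle and lift it to $\tilde x\in\bar E^r$. Then $\beta_r\tilde x=f^r(x')$ for some $x'$ of degree $\le n-1$. By the two claims, $x'$ is a cycle, and its class lies in $\Ker f^{r+1}$ and so is zero. Write $x'=\beta_rx''$. Then $\tilde x-f^r(x'')$ is a cycle lifting $x$. Hence $\phi^{r+1}$ is onto.

  Next let $\tilde x$ be a cycle of degree $\le n$ whose image in $N^r$ is a boundary. As $\phi^r$ is onto, we may change $\tilde x$ by a boundary so that its image is zero. Then $\tilde x=f^r(x')$, and $x'$ is a cycle because $f^r$ is injective in degrees $\le n-1$. So the sequence is exact in the middle on page $r+1$. This completes both inductions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  For odd $p$ let $C=C'\oplus N$. For $p=2$ add one summand $M(2|x|+1,1)$ for each $x$ in a basis of $(QA)_\odd$, corresponding to the pair $Q_1x,\ x^2$. These summands do not change $E^r$ for $r\ge2$, and they make the Poincar\'e series of $S[C]/2$ equal to that of $A$. By Theorem~\ref{thm:realise}, the Bockstein spectral sequences of $Z$ and $S[C]$ are isomorphic as stated, and their pages have the same dimensions for all $r\ge1$. These dimensions determine $\Zp$-homology of finite type, so $H_*(Z;\Zp)\cong H_*(S[C])$.

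  It remains to count the summands $M(n,1)$. For a power series $\pi$ with even part $\pi_\ev$, put
  \[
    \Phi(\pi)=t^{-1}\pi(t)+t^{-2}\pi_\ev(t^p).
  \]
  Let $\pi_F$, $\pi_X$ and $\pi_J$ be the Poincar\'e series of $PH_*(F)$, $PH_*(X)$ and $J$. By Lemma~\ref{lem:QA}, the series of $C/p$ is $\Phi(\pi_F)-1$. Here the second term of $\Phi$ counts the classes $\beta Q_1x$, and we have removed $H_1(F)$.

  Put $\mathsf a=\sum_{I\in\cA}t^{|I|}$. By Lemma~\ref{lem:witt} this is the series of $P\Lambda$; that lemma applies in every degree $m>0$. So Theorem~\ref{thm:G}(ii) gives
  \[
    \pi_F=t^{-1}\mathsf a+\pi_X-\pi_J .
  \]
  In $PH_*(X)$, the tops and the $p$th powers of even classes together have series $t\mathsf u$. The $p$th powers alone have series $\pi_{X,\ev}(t^p)$, and the bottoms are the Bocksteins of the tops. Thus
  \[
    \Phi(\pi_X)=\frac1{1-t^2}+(1+t^{-1})\mathsf u .
  \]
  Our basis of $J$ is in degree-preserving bijection with the admissible sequences having $e(I)\ge0$ and some $\epsilon_l=1$. Those with $\epsilon_1=0$ have series $\mathsf v$, and among them the $p$th powers of even classes are the ones of excess zero. Those with $\epsilon_1=1$ arise by applying $\beta$ to the nonempty admissible sequences with $\epsilon_1=0$ and positive excess, which have series $\mathsf v-\pi_{J,\ev}(t^p)+\mathsf a$. Thus
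  \[
    \Phi(\pi_J)=t^{-1}(1+t^{-1})\mathsf v+t^{-2}\mathsf a .
  \]
  Since $\Phi(t^{-1}\mathsf a)=t^{-2}\mathsf a$, the series of $C/p$ is
  \[
    \frac{t^2}{1-t^2}+(1+t^{-1})(\mathsf u-t^{-1}\mathsf v).
  \]
  The series of $N/p$ is $t^2/(1-t^2)+(1+t^{-1})t^{-2}\mathsf b$. The difference is $(1+t^{-1})\sum\nu_nt^n$, so $C$ has exactly $\nu_n$ summands $M(n,1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
  By \eqref{eq:elem}, $\mathsf p_r$ is the Poincar\'e series of $E^r(S[C])$. A summand $\Z/p^r$ in degree $d$ contributes $t^d+t^{d+1}$ to $\mathsf p_r-\mathsf p_{r+1}$, and no other summand contributes.
\end{proof}

\subsection{Low degrees}

The table in the introduction needs only the summands $M(n,s)$ of $C$ with $n\le11$. For $p=2$ we have, modulo $t^{13}$,
\begin{align*}
  \mathsf u&=t^2+t^3+t^4+3t^6+2t^7+2t^8+t^9+4t^{10}+3t^{11}+4t^{12},\\
  t^{-1}\mathsf v&=t^2+t^3+2t^6+t^7+t^8+2t^{10}+2t^{11}+t^{12},\\
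  t^{-2}\mathsf b&=t^4+t^8+t^{10}+2t^{12}.
\end{align*}
So $M(n,1)$ occurs once for each of $n=6,7,9,10,11$. The sequences in $\cB$ with $(s_1,s_2)=(2,1)$, $(3,2)$ and $(4,2)$ give $M(4,2)$, $M(8,2)$ and $M(10,3)$. For $p=3$ the summands are $M(4,1)$, $M(8,1)$ and $M(11,1)$. For $p=5$ there is only $M(8,1)$, and for larger primes there are none. The table now follows from Corollary~\ref{cor:count}.

\begin{thebibliography}{MMM}

\bibitem[Bo]{Bo} S.~K. Boldsen, \emph{Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. 270 (2012), 297--329.

\bibitem[CLM]{CLM} F.~R. Cohen, T.~J. Lada and J.~P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.

\bibitem[E]{E} J.~Ebert, \emph{The low-dimensional homotopy of the stable mapping class group}, arXiv:0707.1014.

\bibitem[G1]{G1} S.~Galatius, \emph{Mod $p$ homology of the stable mapping class group}, Topology 43 (2004), 1105--1132. Numbering as in arXiv:math/0401168.

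\bibitem[G2]{G2} S.~Galatius, \emph{Secondary characteristic classes of surface bundles}, Algebr. Geom. Topol. 9 (2009), 293--303. Numbering as in arXiv:math/0402226.

\bibitem[GMT]{GMT} S.~Galatius, I.~Madsen and U.~Tillmann, \emph{Divisibility of the stable Miller--Morita--Mumford classes}, J. Amer. Math. Soc. 19 (2006), 759--779.

\bibitem[H]{H} J.~Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985), 215--249.

\bibitem[K]{K} T.~Kashiwabara, \emph{On Brown--Peterson cohomology of $QX$}, arXiv:math/0103236.

\bibitem[LMS]{LMS} L.~G. Lewis, J.~P. May and M.~Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[Ma]{Ma} I.~Madsen, \emph{An integral Riemann--Roch theorem for surface bundles}, arXiv:0901.4240.

\bibitem[MW]{MW} I.~Madsen and M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007), 843--941.

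\bibitem[MMM]{MMM} B.~M. Mann, E.~Y. Miller and H.~R. Miller, \emph{$S^1$-equivariant function spaces and characteristic classes}, Trans. Amer. Math. Soc. 295 (1986), 233--256.

\bibitem[May]{May} J.~P. May, \emph{A general algebraic approach to Steenrod operations}, Lecture Notes in Math. 168, Springer, 1970, 153--231.

\bibitem[MM]{MM} J.~W. Milnor and J.~C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965), 211--264.

\bibitem[RW]{RW} O.~Randal-Williams, \emph{Resolutions of moduli spaces and homological stability}, J. Eur. Math. Soc. 18 (2016), 1--81.

\bibitem[RaW]{RaW} D.~C. Ravenel and W.~S. Wilson, \emph{Bipolynomial Hopf algebras}, J. Pure Appl. Algebra 4 (1974), 41--45.

\bibitem[W1]{W1} W.~S. Wilson, \emph{The $\Omega$-spectrum for Brown--Peterson cohomology. Part I}, Comment. Math. Helv. 48 (1973), 45--55.

\bibitem[W2]{W2} W.~S. Wilson, \emph{Brown--Peterson metastability and the Bendersky--Davis conjecture}, Publ. Res. Inst. Math. Sci. 20 (1984), 1037--1051.

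\end{thebibliography}

\end{document}
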